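\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Fwa}{\mathcal{F}^{\mathrm{wa}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
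\DeclareMathOperator{\Lie}{Lie}

\title{Cohomology of $p$-adic period domains for arbitrary isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the \'etale cohomology groups, with and without compact supports, of all weakly admissible $p$-adic period domains. The isocrystal need not be basic, and the coefficient ring is any $\Z/n$.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a connected reductive group over $\Q_p$, $b$ an element of $G(\breve\Q_p)$ and $\{\mu\}$ a conjugacy class of cocharacters of $G$.
The period domain $\Fwa$ of Rapoport and Zink~\cite{RZ} is the locus of weakly admissible filtrations in the flag variety $\Fl$ of type $\mu$.
The automorphism group $J$ of the isocrystal and a Galois group $\Gamma$ act on its \'etale cohomology, and one of the main problems about period domains is to determine these representations.
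Their alternating sum is known by work of Kottwitz and Rapoport, see~\cite{DOR}.

The individual groups were first calculated for the Drinfeld space, by Schneider--Stuhler~\cite{SS} away from $p$ and by Colmez--Dospinescu--Nizio\l~\cite{CDN} at $p$.
For $G$ quasi-split and $b$ \emph{basic}, Orlik calculated the cohomology with compact supports with coefficients in $\Z/\ell^m$ for sufficiently generic $\ell$, and in $\Q_\ell$ for $\ell\ne p$ \cite{O05,O07}.
Under the same hypothesis, Colmez--Dospinescu--Hauseux--Nizio\l~\cite{CDHN} treated $\Z/p^m$ for odd $p$.
They expected their formula to hold for $p=2$, and suggested that $\Fwa$ satisfies Poincar\'e duality.
Pignon-Ywanne~\cite{PY} proved this duality with coefficients in $\mathbb{F}_p$, again for $G$ quasi-split and $b$ basic.
For general non-basic $b$ the individual groups have not, to our knowledge, been determined for any coefficients.
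In this paper we solve the problem for all $(G,b,\{\mu\})$ and all $\Lambda=\Z/n$.

The answer is as follows.
The Schubert cells of $\Fl$ are indexed by the Weyl group orbit $M$ of $\mu$. Let $l(\xi)$ be the dimension of the cell of $\xi\in M$, and $d=\dim\Fl$.
To $\xi$ we attach an explicit finite complex $C_\xi^\bullet$ whose terms are sums of parabolically induced representations of $J$ (subsection~\ref{ss:complex}).
For $G=\mathrm{GL}_h$, the term $C^k_\xi$ consists of the locally constant functions on the space of flags $0\ne N_1\subsetneq\dots\subsetneq N_k$ of proper subisocrystals with $\xi_1+\dots+\xi_{\dim N_j}>\deg N_j$ for all $j$.
Then, as representations of $J\times\Gamma$,
\begin{align}
H^i_c(\Fwa,\Lambda)&\simeq\bigoplus_{\xi\in M}H^{i-2l(\xi)}(C_\xi^\bullet)(-l(\xi)),\label{eq:main}\\
H^i(\Fwa,\Lambda(d))&\simeq\Hom_\Lambda(H^{2d-i}_c(\Fwa,\Lambda),\Lambda).\label{eq:dual}
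\end{align}
The formula \eqref{eq:main} also holds for $\Z_\ell$ and $\Q_\ell$ with $\ell\ne p$.
The argument has four parts.

(1)
We resolve the constant sheaf on $\Fwa$, extended by zero, by sheaves attached to compact families of unions of Schubert varieties (Proposition~\ref{prop:resolution}).
For basic $b$ this is Orlik's fundamental complex~\cite{O05}.
In general, the Tits building of $J$ has to be replaced by a complex of parabolic subgroups of $G$.

(2)
In \cite{O05,O07,CDHN}, the resulting spectral sequence is handled by weights and by the vanishing of $\Ext^1$ between certain generalized Steinberg representations.
The restrictions on $\ell$ and $p$ come from this vanishing.
Instead, we construct \eqref{eq:main} directly from the cycle classes of Schubert varieties for a Borel subgroup in general position (Theorem~\ref{thm:main}).
Splittings by generic choices are familiar for finite subspace arrangements~\cite{ZZ,DGM}.
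Here the choice is not $J$-invariant, but we show that the cycle classes do not depend on it (Lemma~\ref{lem:independence}).

(3)
We express $H^k(C_\xi^\bullet)$ by generalized Steinberg representations and the cohomology of finite simplicial complexes (Proposition~\ref{prop:steinberg}).
For basic $b$ this gives Orlik's formula for every $n$, including the case $p=2$ left open in \cite{CDHN} (Corollary~\ref{cor:basic}).
For non-basic $b$ the simplicial complexes cannot be avoided: the reduced cohomology of any finite simplicial complex is a direct summand of the cohomology of some period domain (Corollary~\ref{cor:universal}).

(4)
Poincar\'e duality with $p$-torsion coefficients already fails for the open disc.
We prove that it holds for the complement of any compact family of subvarieties in any smooth projective variety (Theorem~\ref{thm:duality}).
This contains \eqref{eq:dual}.
Unlike those in \cite{CDN,PY}, the proof uses no $p$-adic Hodge theory.

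\section{Preliminaries}
Throughout, $\Lambda=\Z/n$ with $n$ arbitrary, except in subsection~\ref{ss:ladic}.
We write $\LC(\Theta)$ (resp.\ $\LC_c(\Theta)$) for the module of locally constant (resp.\ locally constant and compactly supported) $\Lambda$-valued functions on a space $\Theta$.

\subsection{Flag varieties}
Here the base field is any algebraically closed extension of $\overline\Q_p$.
Let $\TT$ be the universal Cartan torus of $G$ and $W$ the Weyl group.
Fix an inner product on $X_*(\TT)_\Q$ which is invariant under $W$ and $\Gal(\overline\Q_p/\Q_p)$.
It defines $(\lambda,\lambda')$ for any two commuting rational cocharacters of $G$.
For a rational cocharacter $\lambda$, let $\lambda^+\in X_*(\TT)_\Q$ be its dominant representative.
Let $P(\lambda)$ be the parabolic subgroup whose Lie algebra is the sum of the non-negative weight spaces of $\lambda$.

Put $\Fl=G/P(\mu)$ and $M=W\mu^+$.
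A Borel subgroup $B$ and a maximal torus $T\subset B$ give an identification $T=\TT$, hence a $T$-fixed point $x_\xi\in\Fl$ with stabilizer $P(\xi)$ for each $\xi\in M$.
The $B$-orbits are the cells $O_\xi(B)=Bx_\xi$, of dimension $l(\xi)=\#\{\alpha>0\mid\langle\alpha,\xi\rangle<0\}$.
For $x\in\Fl$ and a rational cocharacter $\lambda$, take $B\subset P(\lambda)$ and put
\[
(x,\lambda)=(\xi,\lambda^+)\quad\text{if $x\in O_\xi(B)$.}
\]
This does not depend on $B$, because the $P(\lambda)$-orbits in $\Fl$ correspond to the orbits in $M$ of the stabilizer of $\lambda^+$ in $W$.

\begin{lem}\label{lem:slope}
\begin{enumerate}
\item For $c\in\R$, the sets $\{x\mid(x,\lambda)>c\}$ and $\{x\mid(x,\lambda)\ge c\}$ are Zariski closed and $P(\lambda)$-stable.
\item If $T\subset B$, $x\in O_\xi(B)$ and $\lambda\in X_*(T)_\Q$, then $(x,\lambda)\le(\xi,\lambda)$, with equality if $B\subset P(\lambda)$.
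\end{enumerate}
\end{lem}
\begin{proof}
If $O_\eta(B)$ is in the closure of $O_\xi(B)$, then $\eta-\xi$ is a sum of positive coroots.
This gives (1).
The point $x_\xi$ is in the closure of $Tx$, so (1) gives $(x,\lambda)\le(x_\xi,\lambda)=(\xi,\lambda)$.
The case of equality is the definition.
\end{proof}

\subsection{Period domains}
Let $\nu$ be the Newton cocharacter of $b$.
After a $\sigma$-conjugation we may assume that $b$ is $s$-decent for some $s$.
Then $b$ and $\nu$ are defined over $\Q_{p^s}$.
The automorphism group $\bJ$ of the isocrystal is the centralizer of $\nu$ in $G_{\Q_{p^s}}$, with the $\Q_p$-structure given by $\mathrm{Ad}(b)\circ\sigma$ \cite[1.8--1.14]{RZ}.
Put $J=\bJ(\Q_p)$ and $\Gamma=\Gal(\overline\Q_p/E\Q_{p^s})$, where $E$ is the field of definition of $\{\mu\}$.

We regard $\Fl$ and $\Fwa$ as Berkovich spaces over $\Cp$.
\emph{We always assume that $\langle\chi,\mu\rangle=\langle\chi,\nu\rangle$ for every character $\chi$ of $G$ defined over $\Q_p$}, since otherwise $\Fwa$ is empty.
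Let $\mathcal{L}$ be the set of cocharacters of $\bJ$ which are defined over $\Q_p$ and have values in $G_\der$.
The only fact about weak admissibility which we need is the following criterion.

\begin{thm}[{\cite[Theorem~3]{Tot}, \cite[Theorem~9.7.3]{DOR}}]\label{thm:totaro}
A point $x\in\Fl$ is in $\Fwa$ if and only if $(x,\lambda)\le(\nu,\lambda)$ for all $\lambda\in\mathcal{L}$.
\end{thm}

\subsection{The complexes $C_\xi^\bullet$}\label{ss:complex}
Put $\cP=\{P(\lambda)\mid\lambda\in\mathcal{L}\}$.
This is a set of parabolic subgroups of $G$ defined over $\Q_{p^s}$, and $J$ acts on it.
For a maximal split torus $S$ of $\bJ$, let $V_S\subset X_*(S)_\R$ be the span of $\mathcal{L}\cap X_*(S)$.
By a \emph{weight} we mean a non-zero weight of $S$ on $\Lie G$.
The kernels of the weights cut $V_S$ into relatively open cones, the \emph{facets}.
By $\lambda\mapsto P(\lambda)$ we identify the set of facets with a subset $\cP_S$ of $\cP$.
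Given a set $\Delta$ of simple roots of $(\bJ,S)$, let $J_I\subset J$ be the standard parabolic subgroup attached to $I\subset\Delta$.
Let $\Sigma$ be the finite set of facets on which all $\alpha\in\Delta$ are non-negative, and put $I(\tau)=\{\alpha\in\Delta\mid\alpha|_\tau=0\}$ for $\tau\in\Sigma$.

\begin{lem}\label{lem:building}
\begin{enumerate}
\item The facets are simplicial cones.
\item An element $P\in\cP$ is in $\cP_S$ if and only if $S\subset P$, and such tori $S$ are conjugate under $J\cap P$. Any two elements of $\cP$ are in a common $\cP_S$.
\item The set $\Sigma$ is a set of representatives of $J\backslash\cP$, and the stabilizer of $\tau\in\Sigma$ is $J_{I(\tau)}$.
\end{enumerate}
\end{lem}
\begin{proof}
A maximal torus $T\supset S$ of $\bJ$ is a maximal torus of $G$ over $\overline\Q_p$.
Each element of $\Gal(\overline\Q_p/\Q_p)$ acts on $T$ by the restriction of a semilinear automorphism of $G$, so it permutes the coroots of $(G,T)$.
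The space $V_S$ is the fixed part of their span, and the facets are the non-empty intersections of $V_S$ with Weyl facets.
A Weyl facet meeting $V_S$ is Galois stable.
Its fixed part is the open simplicial cone spanned by the orbit sums of the primitive generators of its edges.
This gives (1).

For $P=P(\lambda)$, the group $\bJ\cap P$ is the parabolic $\Q_p$-subgroup of $\bJ$ defined by $\lambda$.
Its maximal split tori are conjugate under $J\cap P$, and one of them contains the image of $\lambda$.
Any two parabolic $\Q_p$-subgroups of $\bJ$ contain a common maximal split torus.
This gives (2).

Each $\lambda\in\mathcal{L}$ is $J$-conjugate to a dominant element of $V_S$, and the stabilizer of $P$ is $J\cap P$.
If $j\tau=\tau'$ with $\tau,\tau'\in\Sigma$, then $j$ conjugates $J_{I(\tau)}$ to $J_{I(\tau')}$.
Hence $j\in J_{I(\tau)}$ and $\tau=\tau'$.
\end{proof}

Therefore $\cP$ is a simplicial complex, in which the faces of $P$ are the elements containing $P$ and the empty simplex is $G$.
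Its maximal simplices are called \emph{chambers}.
Let $\cP_k$ be the set of simplices with $k$ vertices.
As a finite disjoint union of spaces $J/J_I$, it is profinite.
The vertices of a simplex are in distinct $J$-orbits, so an ordering of $J\backslash\cP_1$ orients all simplices.
For a closed subcomplex $\cD\subset\cP$, the simplicial coboundary gives a complex
\[
C^\bullet(\cD)=[\LC(\cD_0)\to\LC(\cD_1)\to\cdots],\qquad \LC(\cD_0)=\Lambda.
\]

For a vertex $Q\in\cP_S$, let $\lambda_Q$ be the primitive cocharacter on the corresponding ray.
It is well-defined up to $J\cap Q$.
For $\xi\in M$ and $P\in\cP$, put
\begin{align*}
\cP^\xi&=\{P\in\cP\mid\text{$(\xi,\lambda_Q^+)>(\nu,\lambda_Q)$ for every vertex $Q$ of $P$}\},\\
Y_P&=\{x\in\Fl\mid\text{$(x,\lambda_Q)>(\nu,\lambda_Q)$ for every vertex $Q$ of $P$}\}.
\end{align*}
The set $Y_P$ is Zariski closed, $Y_G=\Fl$, and for any Borel subgroup $B\subset P$,
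\begin{equation}\label{eq:cells}
Y_P=\bigcup_{\xi\,:\,P\in\cP^\xi}O_\xi(B).
\end{equation}
The subcomplex $\cP^\xi$ is a union of $J$-orbits.
We define $C_\xi^\bullet=C^\bullet(\cP^\xi)$.
With $\Sigma^\xi=\Sigma\cap\cP^\xi$, we have
\begin{equation}\label{eq:terms}
C^k_\xi=\bigoplus_{\tau\in\Sigma^\xi,\ \dim\tau=k}\LC(J/J_{I(\tau)}).
\end{equation}
The group $\Gamma$ acts on $M$, preserves $l$, and fixes each $P\in\cP$ and each $\lambda_Q^+$.
Hence $C^\bullet_{\gamma\xi}=C^\bullet_\xi$ for $\gamma\in\Gamma$.
So $\Gamma$ acts on the right hand side of \eqref{eq:main}, by permuting the summands and through the Tate twists.

\subsection{\'Etale cohomology}
Let $X$ be a projective variety over a complete algebraically closed extension of $\Cp$, identified with its Berkovich space.
This is a compact Hausdorff space.
Unless the \'etale site is mentioned, a sheaf means a sheaf of $\Lambda$-modules on this topological space.
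For a locally closed subset $A$, let $\Lambda_A$ be the constant sheaf on $A$ extended by zero.

Let $\pi$ be the projection from the \'etale site to the topological space and $\cK=R\pi_*\Lambda$.
For a flat sheaf $\cG$, put $\bH^i(\cG)=H^i(X,\cG\otimes\cK)$.
The stalk of $\cK$ at $x$ is the Galois cohomology of the completed residue field of $x$ \cite[4.2.4]{B93}.
Hence $\cK$ is bounded \cite[2.5.1]{B93}, and its formation commutes with restriction to analytic domains and to Zariski closed subsets.
For such a subset $A$, the group $H^i(A)=H^i(A,\cK)$ is therefore the \'etale cohomology.
For an open subset $U$, the group $H^i_c(U)=\bH^i(\Lambda_U)$ is the \'etale cohomology with compact supports.
It agrees with the one for adic spaces used in \cite{O05,CDHN}, see \cite[8.3]{H96}.

We use the following results, which allow $p\mid n$.
\begin{itemize}
\item For algebraic varieties in characteristic zero, analytic and algebraic cohomology agree, with compact supports \cite[7.1]{B93} and without \cite{B95}.
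\item For a separated morphism $q$, the geometric stalks of the \'etale sheaf $R^iq_!\Lambda$ are the groups $H^i_c$ of the geometric fibres \cite[5.3.1]{B93}.
\end{itemize}

\subsection{Families of subvarieties}
A \emph{compact family} in $X$ is a closed subset $Z\subset X\times\Theta$, where $\Theta$ is a metrizable profinite set, such that each fibre $Z_\theta\subset X$ is Zariski closed.
Its \emph{complement} is the open subset $U=X\setminus\bigcup_\theta Z_\theta$.
Let $\cS(Z)$ be the direct image of the constant sheaf under $\mathrm{pr}\colon Z\to X$.
Its stalk at $x$ is $\LC(Z^x)$, where $Z^x=\{\theta\mid x\in Z_\theta\}$. In particular it is flat.
Let $Z^{(k)}\subset X\times\Theta^k$ be the compact family with fibres $Z_{\theta_1}\cap\dots\cap Z_{\theta_k}$, and $Z^{(0)}=X$.

\begin{lem}\label{lem:family}
\begin{enumerate}
\item The $\LC(\Theta)$-module $\bH^i(\cS(Z))$ is the module of sections of a sheaf on $\Theta$ with stalks $H^i(Z_\theta)$.
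\item The \v{C}ech complex $0\to\Lambda_U\to\cS(Z^{(0)})\to\cS(Z^{(1)})\to\cdots$ is exact.
\item The group $H^i_c(U)$ is invariant under extension of the complete algebraically closed base field.
\end{enumerate}
\end{lem}
\begin{proof}
The map $\mathrm{pr}$ is proper with profinite fibres, so $\bH^i(\cS(Z))=H^i(Z,\mathrm{pr}^*\cK)$.
Sheaves on $\Theta$ have no higher cohomology.
Hence (1) follows from topological proper base change for $Z\to\Theta$.
The exactness in (2) is clear at $x\in U$.
At $x\notin U$, a point of $Z^x$ gives a contracting homotopy of the stalk.
By (1) and the algebraic case, the groups $\bH^i(\cS(Z^{(k)}))$ are invariant under extension of the base field.
Hence (3) follows from (2).
\end{proof}

\section{Reduction to Schubert varieties}
\subsection{The fundamental complex}
Since $J$ acts continuously on $\Fl$, the set $\{(x,P)\in\Fl\times\cP_k\mid x\in Y_P\}$ is a compact family.
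Let $\cS^k$ be the attached sheaf.
The coboundary makes $\cS^\bullet$ a complex with $\cS^0=\Lambda_\Fl$.
Its stalk at $x$ is $C^\bullet(\cD_x)$, where $\cD_x=\{P\in\cP\mid x\in Y_P\}$.

\begin{prop}\label{prop:resolution}
The space $\Fwa$ is the complement of the compact family $(Y_Q)_{Q\in\cP_1}$, and the sequence $0\to\Lambda_{\Fwa}\to\cS^0\to\cS^1\to\cdots$ is exact.
\end{prop}
Since our cochains are locally constant, the contractibility of $\cD_x$ as an abstract simplicial complex would not be enough.
We use a filtration as in the proof of the Solomon--Tits theorem, which respects the topology.

\subsection{A filtration of $\cP$}
Fix a chamber $R_0$ and put
\[
\delta(P)=\dim\Lie R_0-\dim(\Lie R_0\cap\Lie P)\qquad(P\in\cP).
\]
By semicontinuity, $\{\delta\le m\}$ is a closed subcomplex of $\cP$.
For a chamber $R$, take $S$ such that $R_0,R\in\cP_S$.
Let $\lambda_1,\dots,\lambda_r$ be the basis of $V_S$ given by the vertices of $R$, and $a_1,\dots,a_r$ the dual basis.
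Each $a_i$ is a positive multiple of a weight.
Put
\[
A_-(R)=\{i\mid\text{$a_i<0$ on the facet $R_0$}\}.
\]
For $A\subset\{1,\dots,r\}$, let $R_A$ be the corresponding face of $R$.

\begin{lem}\label{lem:shelling}
\begin{enumerate}
\item For $P\in\cP$ there is a unique chamber $c(P)\subset P$ such that $\delta(c(P))=\delta(P)$. The map $c$ is continuous on each set $\{\delta=m\}$.
\item We have $c(R_A)=R$ if and only if $A\supset A_-(R)$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $S$ such that $P,R_0\in\cP_S$, and points $\lambda,\lambda'$ of these two facets.
For small $\varepsilon>0$, the point $\lambda+\varepsilon\lambda'$ lies in a chamber $c(P)\subset P$.
Its Lie algebra is $(\Lie P\cap\Lie R_0)+\mathfrak{u}$, where $\mathfrak{u}$ is the Lie algebra of the unipotent radical of $P$.
Hence $\delta(c(P))=\delta(P)$.
If $R\subset P$ is a chamber with $\delta(R)=\delta(P)$, then $\Lie R$ contains $\Lie P\cap\Lie R_0$ and $\mathfrak{u}$.
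So $R=c(P)$.

The set of pairs $(R,P)$ such that $R\subset P$ is a chamber and $\delta(R)\le m$ is compact, so its second projection is a closed map.
Over $\{\delta=m\}$ this projection is bijective, hence a homeomorphism.
This gives the continuity of $c$.

We have $\delta(R_A)=\delta(R)$ if and only if every weight which is positive on $R$ and zero on $R_A$ is positive on $R_0$.
These weights are non-negative combinations of the $a_i$ with $i\notin A$, and they include a positive multiple of each such $a_i$.
This gives (2).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:resolution}}
Fix $x\in\Fl$ and put $f(\lambda)=(x,\lambda)-(\nu,\lambda)$.
Let $R\in\cP_S$ be a chamber and apply Lemma~\ref{lem:slope} (2) with $S\subset T\subset B\subset R$.
We get a linear form $f_R$ on $V_S$ such that
\begin{equation}\label{eq:concave}
f\le f_R\ \text{on $\mathcal{L}\cap V_S$, with equality on the closure of the facet $R$.}
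\end{equation}
Hence $f$ takes a positive value on $\mathcal{L}$ if and only if it is positive at some $\lambda_Q$.
By Theorem~\ref{thm:totaro}, we get the first assertion and the exactness at $x\in\Fwa$.

Assume that $x\notin\Fwa$.
We have to show that $C^\bullet(\cD_x)$ is exact.
Take a vertex $Q_0\in\cD_x$ and choose $R_0\subset Q_0$.
The cochains vanishing on $\{\delta<m\}$ form a finite filtration of $C^\bullet(\cD_x)$ by subcomplexes.
The graded piece has the terms
\[
\LC_c(\cD_x\cap\cP_k\cap\{\delta=m\}).
\]
If $P'$ is a face of $P$ and $\delta(P')=\delta(P)$, then $c(P')=c(P)$.
Hence, via $c$, the graded piece is a complex of modules over $\LC(\cP_r)$, that is, of sheaves on the profinite set $\cP_r$ of chambers.
It is sufficient to check exactness on the stalks.

The stalk at $R$ is zero unless $\delta(R)=m$.
In that case put $A_+(R)=\{i\mid f(\lambda_i)>0\}$.
By Lemma~\ref{lem:shelling}, the stalk is the complex of functions on $\{A\mid A_-(R)\subset A\subset A_+(R)\}$ with the simplicial coboundary.
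It is zero if $A_-(R)\not\subset A_+(R)$.
If $A_-(R)\subsetneq A_+(R)$, it is isomorphic to a shift of the augmented cochain complex of a non-empty simplex, hence exact.

It remains to exclude $A_-(R)=A_+(R)$.
The point $\lambda_{Q_0}\in V_S$ is in the closure of the facet $R_0$.
So $a_i(\lambda_{Q_0})\le0$ for $i\in A_-(R)$ and $a_i(\lambda_{Q_0})\ge0$ for the other $i$.
If $A_-(R)=A_+(R)$, then \eqref{eq:concave} gives
\[
0<f(\lambda_{Q_0})\le f_R(\lambda_{Q_0})=\sum_ia_i(\lambda_{Q_0})f(\lambda_i)\le0,
\]
a contradiction.\qed

\section{Cohomology with compact supports}
\begin{thm}\label{thm:main}
There is a $J\times\Gamma$-equivariant isomorphism
\[
\Phi\colon\bigoplus_{\xi\in M}H^{i-2l(\xi)}(C_\xi^\bullet)(-l(\xi))\xrightarrow{\sim}H^i_c(\Fwa,\Lambda).
\]
It is compatible with reduction of the coefficients.
\end{thm}
The map $\Phi$ will be a product with cycle classes, which we study first.

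\subsection{Generic Schubert varieties}
For a Borel subgroup $B_0$, let $X^\xi(B_0)$ be the closure of $O_{w_0\xi}(B_0)$, where $w_0\in W$ is the longest element.
It has codimension $l(\xi)$.
If $B$ is opposite to $B_0$ and $x_\xi$ is defined by $B\supset B\cap B_0$, then $X^\xi(B_0)$ is the closure of $B_0x_\xi$.
The classes $[X^\xi]\in H^{2l(\xi)}(\Fl)(l(\xi))$ do not depend on $B_0$.
They form the basis dual to the fundamental classes of the closures of the cells $O_\xi(B)$.
The cohomology of a closed union of cells is dual to the span of the fundamental classes of these cells.
Hence, by \eqref{eq:cells},
\begin{equation}\label{eq:basis}
\text{the restrictions of the $[X^\xi]$ with $P\in\cP^\xi$ form a basis of $H^*(Y_P)$.}
\end{equation}

We call $B_0$ \emph{generic} if $\Lie B_0+\Lie Q=\Lie G$ for every $Q\in\cP_1$.
Equivalently, every $Q\in\cP_1$ contains a Borel subgroup opposite to $B_0$.
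For each $Q$, the condition fails on a proper closed subvariety of the variety of Borel subgroups, defined over $\Q_{p^s}$.
Since $\Cp$ has infinite transcendence degree over $\Q_p$, generic Borel subgroups exist over $\Cp$.
They are permuted by $J\times\Gamma$.

Let $U_\xi$ be the complement of the compact family $(Y_Q)_{Q\in\cP_1\setminus\cP^\xi}$.

\begin{lem}\label{lem:disjoint}
If $B_0$ is generic, over any extension of $\Cp$, then $X^\xi(B_0)\subset U_\xi$.
\end{lem}
\begin{proof}
Assume that $X^\xi(B_0)$ meets $Y_Q$.
Take $B\subset Q$ opposite to $B_0$.
The intersection is projective and stable under the torus $B\cap B_0$, so it contains some $x_\eta$.
As $x_\eta$ is in the closure of $B_0x_\xi$, the point $x_\xi$ is in the closure of $Bx_\eta$, hence in $Y_Q$.
So $Q\in\cP^\xi$ by \eqref{eq:cells}.
\end{proof}

Let $B_0$ be generic over $\Cp$.
The cycle class of $X^\xi(B_0)$ is defined in the cohomology with supports in $X^\xi(B_0)$, which is a compact subset of $U_\xi$.
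Hence it gives
\[
z_\xi\in H^{2l(\xi)}_c(U_\xi)(l(\xi)),
\]
whose image in the cohomology of $\Fl$ is $[X^\xi]$.

\begin{lem}\label{lem:independence}
The class $z_\xi$ does not depend on $B_0$.
\end{lem}
\begin{proof}
Let $B_1$ be another generic Borel subgroup over $\Cp$.
There is a Borel subgroup opposite to both, so $B_1=uB_0u^{-1}$ with $u$ unipotent.
Put $g(t)=\exp(t\log u)$ and $B_t=g(t)B_0g(t)^{-1}$.
Let $\Omega$ be the set of points $t$ of the Berkovich affine line such that $B_t$ is generic.
It contains $0$ and $1$, and it is open because $\cP_1$ is compact.
Each $Q$ excludes only finitely many $t$, so the complement of $\Omega$ consists of $\Cp$-points.
Any two points of the line are joined by an arc with no $\Cp$-point in its interior.
Hence $\Omega$ is connected.

Put $l=l(\xi)$ and let $q\colon U_\xi\times\Omega\to\Omega$ be the projection.
By Lemma~\ref{lem:family} (3), the base change map from the constant \'etale sheaf $H^{2l}_c(U_\xi)$ to $R^{2l}q_!\Lambda$ is bijective on geometric stalks.
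So $R^{2l}q_!\Lambda$ is constant.

Pull back the cycle class of $X^\xi(B_0)$ by $\Fl\times\Omega\to\Fl$, $(x,t)\mapsto g(t)^{-1}x$.
We get a class with supports in $\{(x,t)\mid x\in X^\xi(B_t)\}$.
This set is proper over $\Omega$, and it is contained in $U_\xi\times\Omega$ by Lemma~\ref{lem:disjoint}.
Hence the class defines a section of $R^{2l}q_!\Lambda(l)$.
Its values at $0$ and $1$ are the classes defined by $B_0$ and $B_1$.
Since $\Omega$ is connected, they are equal.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:proof}
For $x\in U_\xi$ we have $\cD_x\subset\cP^\xi$.
Hence the restriction of cochains gives a morphism of complexes of sheaves
\begin{equation}\label{eq:restriction}
C_\xi^\bullet\otimes\Lambda_{U_\xi}\to\cS^\bullet.
\end{equation}
By Proposition~\ref{prop:resolution}, it induces a product
\[
H^j(C_\xi^\bullet)\otimes H^m_c(U_\xi)\to H^{j+m}_c(\Fwa).
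\]
We define $\Phi$ on the summand of $\xi$ as the product with $z_\xi$.
This is compatible with reduction of the coefficients.

Let $\gamma\in J\times\Gamma$, where $J$ acts trivially on $M$.
Then $\gamma$ carries the morphism \eqref{eq:restriction} for $\xi$ to the one for $\gamma\xi$, and $X^\xi(B_0)$ to $X^{\gamma\xi}(\gamma B_0)$.
By Lemma~\ref{lem:independence} it carries $z_\xi$ to $z_{\gamma\xi}$.
Hence $\Phi$ is equivariant.

To see that $\Phi$ is bijective, we ignore the Tate twists.
Represent $\cK$ by a bounded below complex.
Let $\mathbf{R}(\cG)$ be the complex of global sections of the Godement resolution of $\cG\otimes\cK$. This is a $\Lambda$-linear functor of $\cG$.
The total complex of $\mathbf{R}(\cS^\bullet)$ calculates $H^*_c(\Fwa)$.
Represent $z_\xi$ by a cocycle in $\mathbf{R}(\Lambda_{U_\xi})$.
Then \eqref{eq:restriction} gives a morphism of double complexes
\[
\bigoplus_\xi C_\xi^\bullet\to\mathbf{R}(\cS^\bullet),
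\]
where $C_\xi^\bullet$ is placed in the row $2l(\xi)$, and this morphism induces $\Phi$.
There are finitely many columns, so it is sufficient to show that it is a quasi-isomorphism on each of them.
On the cohomology of the column $k$ it is the map
\[
\bigoplus_\xi\LC(\cP_k\cap\cP^\xi)\to\bH^*(\cS^k),\qquad(\varphi_\xi)\mapsto\sum_\xi\varphi_\xi[X^\xi].
\]
This map is $\LC(\cP_k)$-linear.
By Lemma~\ref{lem:family} (1), its stalk at $P\in\cP_k$ is the map $\bigoplus_{\xi\,:\,P\in\cP^\xi}\Lambda\to H^*(Y_P)$ given by the classes $[X^\xi]$.
It is bijective by \eqref{eq:basis}.\qed

\subsection{Generalized Steinberg representations}
For $I\subset\Delta$, put $i_I=\LC(J/J_I)$ and $v_I=i_I/\sum_{I'\supsetneq I}i_{I'}$.
Let $D^\bullet_{\xi,I}$ be the subcomplex of $C^\bullet(\Sigma^\xi)$ consisting of the cochains supported on $\{\tau\mid I(\tau)\subset I\}$.
This is the cochain complex of the finite complex $\Sigma^\xi$ relative to its intersection with the union of the walls $\alpha=0$, $\alpha\notin I$.

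\begin{prop}\label{prop:steinberg}
The representation $H^k(C^\bullet_\xi)$ has a finite $J$-stable filtration, split over $\Lambda$, whose associated graded representation is
\[
\bigoplus_{I\subset\Delta}v_I\otimes H^k(D^\bullet_{\xi,I}).
\]
The $\Lambda$-modules $v_I$ are free.
\end{prop}
This is an analogue of the decomposition in \cite{DDJMO}. For the use of the Bruhat filtration below, compare \cite{SS,GK}.
\begin{proof}
First we construct free submodules $s_I\subset i_I$ such that $i_I=\bigoplus_{I'\supset I}s_{I'}$.
For $w$ in the relative Weyl group of $\bJ$, let $|w|$ be its length and $I(w)=\{\alpha\in\Delta\mid|ws_\alpha|>|w|\}$.
The Bruhat cells of $J/J_I$ are indexed by the $w$ with $I\subset I(w)$, and the cell of $w$ maps homeomorphically onto the cell $c_w$ of $w$ in $J/J_{I(w)}$.
The cells of length at most $m$ form a closed subset, in which each cell of length $m$ is open.

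Take a basis of the free module $\LC_c(c_w)$.
Extend each of its elements to a function in $i_{I(w)}$ which vanishes on the other cells of length at most $|w|$.
For $I\subset I(w)$, the pull-back to $J/J_I$ has the same vanishing property, because the projection does not increase the length of a cell, and changes its index only if it lowers the length.
By triangularity, the functions attached to all $w$ with $I\subset I(w)$ form a basis of $i_I$.
We let $s_I$ be the span of those with $I(w)=I$.

Then $s_I\simeq v_I$, and \eqref{eq:terms} gives $C^\bullet_\xi=\bigoplus_Is_I\otimes D^\bullet_{\xi,I}$ as a complex of $\Lambda$-modules.
The sum over $\#I\ge m$ is $J$-stable, since its component at $\tau$ is the sum of the $i_I$ with $I\supset I(\tau)$ and $\#I\ge m$.
The graded piece is $\bigoplus_{\#I=m}v_I\otimes D^\bullet_{\xi,I}$.
Taking the cohomology, we obtain the assertion.
\end{proof}

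\subsection{$\ell$-adic coefficients}\label{ss:ladic}
Let $\ell\ne p$, $\Lambda=\Z_\ell$ and $\cK=R\varprojlim_mR\pi_*(\Z/\ell^m)$.
Then $\bH^i(\Lambda_U)$ is the cohomology $H^i_c(U,\Z_\ell)$ of \cite{H98}, which is the one used in \cite{O07}.
The complex $C^\bullet_\xi$ still consists of locally constant functions.

\begin{cor}
The equivariant isomorphism \eqref{eq:main} holds for $\Z_\ell$, hence for $\Q_\ell$.
\end{cor}
\begin{proof}
For an algebraic variety, $H^*_c(-,\Z_\ell)$ agrees with the algebraic $\ell$-adic cohomology \cite[\S4]{H98}.
Apply this to $\Fl$ and to $\Fl\setminus Y$, where $Y$ is Zariski closed.
We see that $H^*(Y,\cK)$ is the algebraic $\ell$-adic cohomology of $Y$.
So the construction in subsection~\ref{ss:proof}, for one generic $B_0$, gives a bijection $\Phi$ which is compatible with reduction modulo $\ell^m$.
Proposition~\ref{prop:steinberg} holds with the same proof, so the source of $\Phi$ is a direct sum of finitely generated $\Z_\ell$-modules.
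Hence it embeds into the product of the corresponding groups for the rings $\Z/\ell^m$, and so does the target.
The equivariance now follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Poincar\'e duality}
In this section $X$ is any connected smooth projective variety of dimension $d$ over $\Cp$.

\begin{thm}\label{thm:duality}
Let $U$ be the complement of a compact family in $X$.
Then the cup product and the trace of $X$ give isomorphisms
\[
H^i(U,\Lambda(d))\xrightarrow{\sim}\Hom_\Lambda(H^{2d-i}_c(U,\Lambda),\Lambda).
\]
\end{thm}
By Proposition~\ref{prop:resolution} this applies to $\Fwa$. The pairing is natural, so we get the equivariant isomorphism \eqref{eq:dual}.

Since $\Z/n$ is self-injective, the five lemma reduces the theorem to $\Lambda=\mathbb{F}_\ell$, where $\ell$ is a prime.
We assume this from now on and ignore the Tate twists.
The case of interest is $\ell=p$, the other being contained in \cite[7.3]{B93}.
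We call a filtered direct or inverse system \emph{essentially zero} if for each index there is a larger index such that the transition map between the two is zero.

\subsection{Discs}
Let $\BB(r)$ (resp.\ $\BB^\circ(r)$) be the closed (resp.\ open) disc of radius $r\in|\Cp^\times|$ around $0$.
For an affinoid $A$ and a disc or affine line $D$, let $\widetilde H^i(A\times D)$ be the kernel of the restriction $H^i(A\times D)\to H^i(A\times\{0\})$.
This group is not zero in general.
As for the Picard group in \cite{KST}, homotopy invariance is recovered by varying the radius.

\begin{lem}\label{lem:disc}
The restriction $\widetilde H^i(A\times\BB(r))\to\widetilde H^i(A\times\BB(|p|^2r))$ is zero.
\end{lem}
\begin{proof}
Let $q_r\colon A\times\BB(r)\to A$ be the projection.
It is topologically proper, so the stalks of the \'etale sheaves $R^jq_{r*}\Lambda$ are the cohomology groups of closed discs over algebraically closed fields.
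These are $\Lambda$ for $j=0$, the units modulo $\ell$-th powers for $j=1$, and zero for $j\ge2$ \cite[6.1]{B93}.
Splitting off $\Lambda$ by the zero section, we get $\widetilde H^i(A\times\BB(r))=H^{i-1}(A,R^1q_{r*}\Lambda)$, compatibly with restriction.
A unit $u$ on a disc of radius $r$ with $u(0)=1$ satisfies $|u-1|<|p|^2\le|p|^{p/(p-1)}$ on the disc of radius $|p|^2r$.
By the binomial series it is an $\ell$-th power there.
So the restriction map between the sheaves $R^1q_{r*}\Lambda$ is zero.
\end{proof}

\subsection{Zariski open subsets}
\begin{prop}\label{prop:tubes}
Let $U\subset X$ be Zariski open, and let $V$ run through the relatively compact open subsets of $U$.
Then the kernels and the cokernels of
\[
H^i(U)\to H^i(V),\qquad H^i_c(V)\to H^i_c(U)
\]
form essentially zero systems.
\end{prop}
\begin{proof}
The assertion says that these maps are isomorphisms of pro-objects and ind-objects, respectively.
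It depends only on $U$.
So, by resolution of singularities, we may assume that $Y=X\setminus U$ is a union of smooth subvarieties all of whose intersections are smooth.
If the assertion holds for $U_1$, $U_2$ and $U_1\cup U_2$, then it holds for $U_1\cap U_2$.
Indeed, the sets $V_1\cup V_2$ and $V_1\cap V_2$ are cofinal, and we can apply the five lemma to the Mayer--Vietoris sequences.
By induction on the number of subvarieties, we may assume that $Y$ is smooth.
Blowing it up, we may assume that it is a smooth divisor.

The set $N=X\setminus V$ runs through the closed neighbourhoods of $Y$, and $\Lambda_U/\Lambda_V=\Lambda_{N\setminus Y}$.
Let $A$ be $X$ or an affinoid domain in $X$, and put
\[
F^i_N(A)=H^i(A,\Lambda_{N\setminus Y}\otimes\cK),\qquad
L^i_N(A)=\Ext^i_A(\Lambda_{N\setminus Y}|_A,\cK|_A).
\]
We show that both systems are essentially zero. The case $A=X$ is the proposition.

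First assume that $A'=A\cap Y$ is affinoid and has a neighbourhood in $A$ isomorphic to $A'\times\BB(1)$, with $A'$ as the zero section.
By compactness, we may replace the sets $N\cap A$ by the tubes $A'\times\BB(r)$ with $r\to0$.
Then $F^i$ becomes $\widetilde H^i(A'\times\BB(r))$, which is essentially zero by Lemma~\ref{lem:disc}.
By excision, $L^i$ can be calculated in $A'\times\mathbb{P}^1$.
In the coordinate at infinity, it is the relative cohomology of the pair $(A'\times\mathbb{A}^1,A'\times\BB^\circ(1/r))$.
The inverse system $\widetilde H^*(A'\times\BB^\circ(1/r))$ is essentially zero by Lemma~\ref{lem:disc}.
Hence $\widetilde H^*(A'\times\mathbb{A}^1)=0$ by the Milnor sequence.
So $L^i\simeq\widetilde H^{i-1}(A'\times\BB^\circ(1/r))$ is essentially zero.

In general, by Kiehl's theorem on tubular neighbourhoods \cite[1.18]{Kie}, $A$ has a finite covering by affinoid domains of the kind just treated.
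We use induction on $i$, for all $A$ simultaneously. Both systems vanish for $i<0$.
Consider the terms $E_1^{j,i-j}$ of the \v{C}ech spectral sequences of this closed covering.
For $j=0$ they are essentially zero by the previous paragraph.
For $j>0$ they are essentially zero by induction, as the intersections are affinoid.
So $F^i_N(A)$ and $L^i_N(A)$ are finite extensions of essentially zero systems, hence essentially zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:duality}}
The compact space $X$ is metrizable, because $\Cp$ has a countable dense subfield.
Its topological dimension is at most $d$ \cite[1.2.18]{B93}.
So sheaves on $X$ have flabby resolutions of bounded length.
Since $\Lambda$ is a field, these are injective resolutions, and topological Verdier duality $\mathbb{D}$ is available \cite[II, III]{KS}.
The product on $\cK$ and the trace $R\Gamma(X,\cK)\to\Lambda[-2d]$ define a morphism $\cK\to(\mathbb{D}\cK)[-2d]$.
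On an open subset $V$ it induces the map $H^i(V)\to\Hom(H^{2d-i}_c(V),\Lambda)$ given by the cup product.
Let $\cE$ be its cone, a bounded complex.
We have to show that $H^*(U,\cE)=\Ext^*(\Lambda_U,\cE)$ vanishes.

\begin{lem}\label{lem:orthogonal}
For every compact family $Z\subset X\times\Theta$, we have $\Ext^*(\cS(Z),\cE)=0$.
\end{lem}
\begin{proof}
Let $Y\subset X$ be Zariski closed, and let $N$ run through its closed neighbourhoods.
By algebraic Poincar\'e duality for $X\setminus Y$ and Proposition~\ref{prop:tubes}, the system $H^*(X\setminus N,\cE)$ is essentially zero.
We also have $H^*(X,\cE)=0$.
Hence the system $\Ext^*(\Lambda_N,\cE)$ is essentially zero. It is concentrated in a fixed finite range of degrees.

Fix metrics on $X$ and $\Theta$.
By an \emph{approximation} we mean a finite partition of $\Theta$ into non-empty open subsets $\Theta_j$, together with closed subsets $N_j\subset X$ such that $N_j$ is a neighbourhood of $Z_\theta$ for all $\theta\in\Theta_j$.
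We construct a sequence of approximations, starting with $(\Theta,X)$.

Assume that the $m$-th one is given.
For $\theta\in\Theta_j$, take a closed neighbourhood $N_\theta\subset N_j$ of $Z_\theta$, lying within distance $1/m$ of $Z_\theta$, such that
\[
\Ext^*(\Lambda_{N_\theta},\cE)\to\Ext^*(\Lambda_{N_j},\cE)
\]
is zero.
Since $Z$ is closed and $X$ is compact, $N_\theta$ is a neighbourhood of $Z_{\theta'}$ for all $\theta'$ in some compact open neighbourhood of $\theta$ in $\Theta_j$ of diameter less than $1/m$.
Finitely many of these neighbourhoods cover $\Theta$.
Shrinking them to a partition, we get the next approximation.

Let $\cG_m=\bigoplus_j\Lambda_{N_j}$ be the sheaf attached to the $m$-th approximation.
Restriction gives maps $\cG_m\to\cG_{m+1}$, which induce zero on $\Ext^*(-,\cE)$.
The sets $\bigcup_jN_j\times\Theta_j$ decrease to $Z$, and the meshes of the partitions tend to zero.
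So the stalk of $\varinjlim\cG_m$ at $x$ is $\LC(Z^x)$, that is, $\varinjlim\cG_m=\cS(Z)$.
The lemma follows from the Milnor sequence.
\end{proof}

Now let $U$ be the complement of $Z$, and let $\mathcal{Z}^k$ be the kernel of $\cS(Z^{(k)})\to\cS(Z^{(k+1)})$.
By Lemma~\ref{lem:family} (2) and Lemma~\ref{lem:orthogonal}, applied to the families $Z^{(k)}$, we have
\[
\Ext^i(\Lambda_U,\cE)\simeq\Ext^{i+k}(\mathcal{Z}^k,\cE)
\]
for all $k\ge0$.
Since $\cE$ has a bounded injective resolution, the right hand side is zero for large $k$.\qed

\section{Examples}
\subsection{Basic isocrystals}
Assume that $b$ is basic.
Then $\bJ$ is an inner form of $G$, and $\Sigma$ is the simplex spanned by the basis $(\omega_\alpha)_{\alpha\in\Delta}$ of $V_S$ dual to $\Delta$.
Put
\[
I_\xi=\{\alpha\in\Delta\mid(\xi,\omega_\alpha^+)\le(\nu,\omega_\alpha)\},\qquad n_\xi=2l(\xi)+\#(\Delta\setminus I_\xi).
\]

\begin{cor}\label{cor:basic}
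For every prime $p$ and every $\Lambda=\Z/n$, we have $J\times\Gamma$-equivariant isomorphisms
\begin{align*}
H^i_c(\Fwa,\Lambda)&\simeq\bigoplus_{n_\xi=i}v_{I_\xi}(-l(\xi)),\\
H^{2d-i}(\Fwa,\Lambda)&\simeq\bigoplus_{n_\xi=i}\Hom_\Lambda(v_{I_\xi},\Lambda)(l(\xi)-d).
\end{align*}
\end{cor}
\begin{proof}
The complex $D^\bullet_{\xi,I}$ has a basis indexed by the sets $I'$ with $I_\xi\subset I'\subset I$.
It is exact unless $I=I_\xi$, in which case it is $\Lambda$ in degree $\#(\Delta\setminus I_\xi)$.
Apply Theorem~\ref{thm:main}, Proposition~\ref{prop:steinberg} and Theorem~\ref{thm:duality}.
\end{proof}
This recovers the formulas for torsion coefficients in \cite{O05,CDHN,PY} and removes their restrictions on $\ell$ and $p$.

\subsection{$G=\mathrm{GL}_h$}
Let $N$ be the isocrystal of $b$, and write $\deg$ for the sum of the slopes.
The vertices of $\cP$ are the stabilizers of the non-zero proper subisocrystals $N'$, and the simplices correspond to flags.
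Since $\xi_1+\dots+\xi_h=\deg N$, the vertex $N'$ is in $\cP^\xi$ if and only if
\begin{equation}\label{eq:GL}
\xi_1+\dots+\xi_{\dim N'}>\deg N'.
\end{equation}

For instance, let $N$ have the slopes $(0,0,1,1)$ and let $\mu=(2,2,0,-2)$.
Then $J=\mathrm{GL}_2(\Q_p)\times\mathrm{GL}_2(\Q_p)$.
For $\xi=(2,-2,0,2)$ we have $l(\xi)=3$, and \eqref{eq:GL} holds exactly when $\dim N'=1$.
Hence
\[
\bigl(\LC(\mathbb{P}^1(\Q_p)\sqcup\mathbb{P}^1(\Q_p))/\Lambda\bigr)(-3)
\]
is a direct summand of $H^7_c(\Fwa,\Lambda)$.
It contains the reducible principal series $\LC(\mathbb{P}^1(\Q_p))$ of each factor of $J$.

\begin{cor}\label{cor:universal}
Let $K$ be a finite simplicial complex.
There are a period domain $\Fwa$ for a general linear group and an integer $l$ such that $\widetilde H^j(K,\Lambda)(-l)$ is a direct summand of $H^{j+1+2l}_c(\Fwa,\Lambda)$ for all $j$ and all $\Lambda=\Z/n$.
The same holds with coefficients in $\Z_\ell$ for every prime $\ell$.
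In particular, every finite abelian $\ell$-group is a direct summand of the integral cohomology of some period domain.
\end{cor}
\begin{proof}
Number the vertices of $K$ by $1,\dots,m-1$.
Let $N=N_1\oplus\dots\oplus N_m$, where $N_a$ is simple of dimension $2^a$ and degree $1$, and put $h=\dim N$.
The subisocrystals are the $N_A=\bigoplus_{a\in A}N_a$ for $A\subset\{1,\dots,m\}$.
We have $\deg N_A=\#A$, and $\dim N_A$ determines $A$.
So we can define $\xi\in\Z^h$ by
\[
\xi_1+\dots+\xi_k=
\begin{cases}
\#A+1&(\text{$k=\dim N_A$ for a non-empty face $A$ of $K$}),\\
m&(k=h),\\
0&(\text{otherwise}).
\end{cases}
\]
Let $\{\mu\}$ be the class of $\xi$ and $l=l(\xi)$.
By \eqref{eq:GL}, the complex $\cP^\xi$ is the barycentric subdivision of $K$.
Hence $H^{j+1}(C_\xi^\bullet)=\widetilde H^j(K,\Lambda)$, and Theorem~\ref{thm:main} gives the first assertion.
Since $\cP$ is finite, $\Fwa$ is Zariski open in $\Fl$.
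So its cohomology with coefficients in $\Z_\ell$ is the limit of the finite groups for $\Z/\ell^a$, and we can pass to the limit in Theorem~\ref{thm:main}.
\end{proof}

\end{document}
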